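\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Cartan geometries of nonzero Euler characteristic]{Uniformization of complex Cartan geometries of nonzero Euler characteristic}
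\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A compact complex manifold with nonzero Euler characteristic and nonnegative Kodaira dimension carries a holomorphic Cartan geometry just when it is a quotient of a bounded symmetric domain. In any Kodaira dimension, nonzero Euler characteristic forces every Cartan geometry to be parabolic, and every normal parabolic geometry with simple group to be flat. The manifolds are not assumed to be K\"ahler.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A basic problem about holomorphic Cartan geometries is to decide which compact complex manifolds carry one, and when it can be curved.

\begin{theorem}\label{thm:uniform}
Let $M$ be a compact complex manifold with $\chi(M)\ne0$ and nonnegative Kodaira dimension. Then $M$ carries a holomorphic Cartan geometry, with some model, if and only if its universal cover is a bounded symmetric domain.
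\end{theorem}

\noindent Here $\chi$ is the topological Euler characteristic. Compact manifolds are connected and of positive dimension. A model $G/H$ is connected, $G$ acts on it faithfully, and $H$ has finitely many components. There is no K\"ahler hypothesis: projectivity is part of the conclusion. Without the assumption on Kodaira dimension we have the following two results.

\begin{theorem}\label{thm:general}
Suppose that a compact complex manifold $M$ with a nonzero Chern number carries a holomorphic Cartan geometry modelled on $G/H$. Then $G$ is semisimple, $G/H$ is a rational homogeneous variety, and $\chi(M)\neq0$. The curvature is annihilated by the tangent vectors of a holomorphic foliation with compact leaves, whose codimension is at most the algebraic dimension of $M$.
\end{theorem}

\begin{theorem}\label{thm:simple}
Let $G$ be a connected simple group and $Q$ a parabolic subgroup. For a holomorphic Cartan geometry modelled on $G/Q$, on a compact complex manifold $M$ with $\chi(M)\ne0$, exactly one of the following holds.
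\begin{enumerate}
\item $M$ is projective, and the geometry is lifted from a compact quotient $Y$ of a bounded symmetric domain. The compact dual of the domain is $G/P$, with $Q\subset P\neq G$, and $M\to Y$ is a bundle with fiber $P/Q$.
\item The geometry is flat, every holomorphic section of a tractor bundle is parallel, and $H^0(M,(T^*M)^{\otimes k})=0$ for all $k\ge1$.
\end{enumerate}
In both cases $M$ carries a flat geometry modelled on $G/Q$. If the given geometry is normal, then it is itself flat.
\end{theorem}

Many classical structures are equivalent, after passing to a finite cover, to normal parabolic geometries with simple group \cite{CS}. For instance:

\begin{corollary}
On a compact complex manifold of nonzero Euler characteristic, every holomorphic conformal structure (in dimension at least $3$), almost Grassmannian structure, Lagrangian contact structure or $(2,3,5)$ distribution is flat.
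\end{corollary}

McKay \cite{McKayComplete} proved that complete complex parabolic geometries are flat, by showing that their circles are rational, and suggested that curvature should be rare on smooth projective varieties. Most global results depend either on rational curves or on a K\"ahler metric. Kobayashi and Ochiai \cite{KO1,KO2} treated projective connections on surfaces, and structures modelled on Hermitian symmetric spaces on K\"ahler--Einstein manifolds; see also \cite{McKayKE}. Hwang and Mok \cite{HM} treated uniruled varieties. Biswas and McKay \cite{BM} showed that a rational curve in a compact K\"ahler manifold makes every Cartan geometry descend to a lower dimension. For the classification on projective varieties see Jahnke and Radloff \cite{JR} and McKay \cite{McKayProj}. Outside the K\"ahler class, the closest work is that of Dumitrescu \cite{Dum}. Following Gromov \cite{Gromov}, he showed that a shortage of meromorphic functions produces local Killing fields. This was applied to manifolds of algebraic dimension zero in \cite{BDM}.

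Our main step goes in the opposite direction: when $\chi(M)\ne0$, no local Killing field is transverse to the flat directions of the geometry (Theorem~\ref{thm:killing}). The Killing fields form a local system, which might have large monodromy, so there is no group acting on $M$. We nevertheless prove a version of Borel's fixed point theorem for this local system, in which the fixed points carry a nonzero characteristic number. We then find an invariant curve through such a point along which the geometry is polynomial, and use the curve to show that the characteristic number is zero. Once the Killing fields are gone, the space of leaves is algebraic and classical methods apply.

\section{Cartan connections}
Everything is holomorphic unless we say otherwise. Our references for the basic theory are \cite{CS,Sharpe}.

\subsection{Curvature and tractors}
\begin{definition}
A \emph{Cartan geometry} on $M$ modelled on $G/H$ is a principal $H$-bundle $E_M\to M$ with an $H$-equivariant $\fg$-valued $1$-form $\omega$ which trivializes $TE_M$ and restricts to the Maurer--Cartan form on the fibers. For $A\in\fg$ let $\vec A=\omega^{-1}(A)$. The \emph{curvature} $\kappa\colon E_M\to\Lambda^2(\fg/\fh)^*\otimes\fg$ is given by
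\[
\omega([\vec A,\vec B])=[A,B]-\kappa(A,B).
\]
If $H'\subset H$ is a closed subgroup, the same form defines a geometry on $E_M/H'$, called the \emph{lift}.
\end{definition}

The form $\omega$ extends to a principal connection on $E_M\times_HG$. The vector bundles associated to finite dimensional $G$-modules $W$ are the \emph{tractor bundles}. Their sections, called \emph{tractors}, are the $H$-equivariant functions $F\colon E_M\to W$. The curvature is a tractor, with values in $\Lambda^2\fg^*\otimes\fg$. Put
\[
DF(A)=\vec AF,\qquad \nabla_AF=\vec AF+A\cdot F .
\]
Both $DF$ and $\nabla F$ are tractors with values in $\fg^*\otimes W$. The tractor $F$ is \emph{parallel} if $\nabla F=0$.

\subsection{Development}
Given a map from a disk to $M$, lift it to a map $c$ into $E_M$ and solve $\gamma^{-1}d\gamma=c^*\omega$ for a map $\gamma$ into $G$. We call $(\gamma H,\ \gamma\cdot F(c))$ the \emph{development} of the curve and of $F$. A different choice of $c$ and $\gamma$ only translates it by a constant element of $G$. We have
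\begin{equation}\label{eq:dev}
(\gamma\cdot F(c))'=\gamma\cdot\nabla_{\omega(c')}F.
\end{equation}

\subsection{Characteristic numbers}
On any compact complex manifold, characteristic numbers can be computed from Atiyah classes \cite{Atiyah}. Indeed the curvature of a smooth connection of type $(1,0)$ has components of types $(2,0)$ and $(1,1)$, and only the second contributes in top degree. We use this through a form of Bott's vanishing argument \cite{Bott}.

\begin{lemma}\label{lem:bott}
Let $L_1,\dots,L_N$ be line bundles on a compact complex manifold of dimension $N$. Suppose that, for some $r<N$, each of $L_1,\dots,L_{r+1}$ has local holomorphic connections whose differences lie in one fixed subsheaf of $\Omega^1$ of rank at most $r$. Then $\int c_1(L_1)\cdots c_1(L_N)=0$.
\end{lemma}
\begin{proof}
The differences are \v Cech cocycles for the Atiyah classes. The cup product of these $r+1$ cocycles is identically zero.
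\end{proof}

\begin{proposition}\label{prop:model}
If a compact complex manifold with a nonzero Chern number has a Cartan geometry modelled on $G/H$, then $\fg$ is semisimple and $\fh$ is parabolic.
\end{proposition}
\begin{proof}
Passing to a finite cover, assume that $H$ is connected. Let $\fb\subset\fh$ be a maximal solvable subalgebra and $B\subset H$ the corresponding connected subgroup. Then $X=E_M/B$ is a bundle of flag varieties over $M$. Multiply the given Chern monomial by the Euler class of the fibers, and apply Lie's theorem. We find a nonzero monomial of top degree in the classes $c_1(L_\lambda)$ on $X$, where $\lambda$ runs over the weights of $B$ on $\fg/\fb$.

Let $\fb'\supset\fb$ be a maximal solvable subalgebra of $\fg$. Each $\lambda$ is the restriction of a weight of $\fb'$ on $\fg$. So it extends to some $\tilde\lambda\in\fg^*$ vanishing on $[\fb',\fb']$. For local sections $e_b=e_ah$ of $E_M\to X$,
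\[
\lambda(h^{-1}dh)=\tilde\lambda(e_b^*\omega)-\tilde\lambda(e_a^*\omega)+(\tilde\lambda-\tilde\lambda\circ\Ad_h^{-1})(e_a^*\omega).
\]
The last term annihilates the subbundle $E_M\times_B(\fb'/\fb)$ of $TX$. Lemma~\ref{lem:bott} therefore forces $\fb'=\fb$. In particular $\fh$ contains the radical of $\fg$, which is zero because $G$ acts faithfully. So $\fg$ is semisimple and $\fh$ contains a Borel subalgebra.
\end{proof}

After passing to a finite cover of $M$, we can thus assume that $G$ is a connected semisimple group of adjoint type and that $H=Q$ is parabolic. \emph{We do so from now on.} The next lemma is a version of Hirzebruch proportionality; relations of this kind are studied in \cite{KO2,McKayChar}.

\begin{lemma}\label{lem:prop}
Let $\phi$ be a polynomial of top degree in the Chern classes of bundles associated to $Q$-modules. Then
\[
\int_M\phi=\frac{\chi(M)}{\chi(G/Q)}\int_{G/Q}\phi .
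\]
\end{lemma}
\begin{proof}
Multiplying by the Euler class of the fibers as above, we reduce to the case where $Q$ is a Borel subgroup. Integration is then a linear form on polynomials of degree $\dim G/Q$ in the weights. The Weyl invariant polynomials of positive degree give characteristic classes of $E_M\times_QG$, which has a holomorphic connection. So integration vanishes on the ideal which they generate. The quotient by this ideal is one dimensional in top degree. The Euler class determines the constant of proportionality.
\end{proof}

\section{The null foliation}\label{sec:null}
Fix a geometry modelled on $G/Q$ on a compact complex manifold $M$ of dimension $n$. Fix also a tractor $\sigma$, possibly zero, and regard it as part of the geometry.

\subsection{The transverse geometry}
\begin{definition}
The \emph{null algebra} is
\[
\fp=\{A\in\fg:\ \kappa(A,\cdot)=0\text{ and }\nabla_A\sigma=0\text{ at every point of }E_M\}.
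\]
\end{definition}

The two conditions say that $\omega([\vec A,\vec C])=[A,C]$ for all $C$, and that $\vec A\sigma=-A\sigma$. Both pass to brackets. So $\fp$ is the Lie algebra of a parabolic subgroup $P\supset Q$. Write $G=G'\times G''$, where $G'$ is the product of the simple factors contained in $P$. Put $m=\dim G/P$, and let $o\in G/P$ be the base point.

The subbundle $\cF=E_M\times_Q(\fp/\fq)\subset TM$ is a foliation of codimension $m$, the \emph{null foliation}. Its local leaf spaces carry geometries modelled on $G/P$ (\v Cap \cite{Cap}; compare \cite{BM}). Explicitly, restrict the connection form of $E_M\times_QG$ to $E_M\times_QP$. Its kernel is a flat connection along the leaves. By the definition of $\fp$, this connection preserves $\omega$ and $\sigma$, so these descend.

Choose finitely many foliation charts, each relatively compact in a larger one, which cover $M$. Let $T$ be the disjoint union of their leaf spaces, which we take to be polydisks. Let $E\to T$ be the resulting $P$-bundle, with $\omega$, $\kappa$ and $\sigma$.

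A \emph{local automorphism} is an isomorphism between the parts of $E$ over two open subsets of $T$ which preserves $\omega$ and $\sigma$. The transition maps of the foliation are local automorphisms. Hence any object on $T$ invariant under local automorphisms pulls back to a global object on $M$.

A \emph{Killing field} is an infinitesimal local automorphism $\xi$. The function $s=\omega(\xi)$ satisfies
\begin{equation}\label{eq:killing}
\vec As=[s,A]-\kappa(s,A),\qquad\text{that is,}\qquad\nabla_As=-\kappa(s,A).
\end{equation}
Evaluation of $s$ at $e\in E$ identifies the germs of Killing fields with a subspace $\fk_e\subset\fg$. Up to sign, their bracket is $[A,B]-\kappa_e(A,B)$. This agrees with the bracket of $\fg$ when $A\in\fp$.

\subsection{Jets}
For an integer $k$, consider the tractor
\[
j=\bigl(D^i(\kappa,\sigma)\bigr)_{0\le i\le k}\colon E\to\JJ ,
\]
where $\JJ$ is the appropriate $G$-module. The following is the analytic form of Cartan's equivalence theorem and of the extension theorem for Killing fields.

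\begin{lemma}[see \cite{Gromov,Melnick,Pecastaing,McKayIntro}]\label{lem:frob}
The germs of Killing fields form a local system $\fk$ of Lie algebras. For all large $k$:
\begin{enumerate}
\item $j(e)=j(e')$ just when some local automorphism takes $e$ to $e'$;
\item $\fk_e=\{A\in\fg:(\vec Aj)(e)=0\}$.
\end{enumerate}
\end{lemma}

The references give these conclusions when derivatives of all orders are used. A single finite $k$ suffices on all of $E$ for the following reason. In a trivialization, the equations are holomorphic near a closed polydisk and regular on $P$ or $P\times P$, and such functions form a Noetherian ring \cite{Frisch}. Increasing $k$ once more, we can read off the subspace $\fk_e$ from $j(e)$ by linear equations. Its bracket is then also an algebraic function of $j(e)$.

\begin{lemma}\label{lem:immersion}
For large $k$, if $\nabla_Aj$ vanishes at one point of $E$, then $A\in\fp$. Hence the development of $j$ along a nonconstant curve in $T$ is nonconstant.
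\end{lemma}
\begin{proof}
By the Noetherian property we may assume that $(\nabla_Aj)(e)=0$ for every $k$. Put $\Xi(B)=(\kappa(B,\cdot),\nabla_B\sigma)$ for $B\in\fg$. Each $D^i\Xi$ is a $G$-equivariant linear function of the jets, so $(\nabla_AD^i\Xi)(e)=0$. For $B\in\fp$ the function $D^i\Xi(B)$ is identically zero, and therefore
\[
0=(\nabla_AD^i\Xi)(B)=-D^i\Xi([A,B])\quad\text{at }e.
\]
So $\Xi([A,B])$ vanishes to infinite order at $e$. By analyticity it vanishes on a component of $E$, hence on an open subset of $E_M$, hence on $E_M$. Thus $[A,\fp]\subset\fp$, and parabolic subalgebras are their own normalizers. The last statement follows from \eqref{eq:dev}.
\end{proof}

We fix $k$ large enough for both lemmas.

\section{Curves in rational homogeneous varieties}
This section concerns only the model $G/P$.

\begin{lemma}\label{lem:curve}
Let $S\subset P$ be a connected solvable algebraic subgroup not contained in $G'$. At least one of the following holds.
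\begin{enumerate}
\item[(a)] There is an $\mathfrak{sl}_2$-triple $(u,h,f)$ with $u\in\operatorname{Lie}S$, $h\in\fp$ and $f\notin\fp$.
\item[(b)] There are an element $A\in\fg\setminus\fp$ and a semisimple element $h\in\fg$ with integer eigenvalues such that:
\begin{itemize}
\item all components of $A$ have positive $h$-weight;
\item all components of any $S$-fixed vector in any $G$-module have nonnegative $h$-weight;
\item for some character $\lambda$ of $S$, we have $p\exp(\tau A)o=\exp(\lambda(p)\tau A)o$ for all $p\in S$ and $\tau\in\C$.
\end{itemize}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S''\neq1$ be the image of $S$ in $G''$. The group $G''$ acts faithfully on $G/P$. Consequently every nontrivial torus in $P\cap G''$ has a nonzero weight on $\fg/\fp$.

Suppose first that $S''$ is a torus. Take a weight vector $A\in\fg''\setminus\fp$ of nonzero weight. Take for $h$ the generator of a cocharacter of $S$ which is positive on this weight. Then (b) holds.

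Otherwise, choose $u''\ne0$ in the Lie algebra of the unipotent radical of $S''$, spanning an $S''$-stable line. Lift it to a nilpotent element $u=u'+u''$ of $\operatorname{Lie}S$. Complete $u'$ and $u''$ to triples in $\fg'$ and $\fg''$, the first being zero if $u'=0$. Their sum is a triple $(u,h,f)$. Every $S$-fixed vector is killed by $u$, so has components only in nonnegative $h$-weights. Let $\fn\subset\fg''$ be the sum of the positive weight spaces. It is the nilradical of the Jacobson--Morozov parabolic subgroup $P_u\subset G''$ of $u''$. Since $S''$ preserves the line $\C u''$, it lies in $P_u$.

Suppose that $\fn\not\subset\fp$. The connected solvable group $S''\exp\fn$ preserves a complete flag $(\fn_i)$ in $\fn$. Take the first $i$ with $\fn_i\not\subset\fp$, and take $A\in\fn_i\setminus\fn_{i-1}$. Then
\[
\exp(\fn_i)o=\exp(\C A)\exp(\fn_{i-1})o=\exp(\C A)o
\]
is an $S$-stable affine line with coordinate $\tau$. As $S$ fixes $\tau=0$, it acts through a character. So (b) holds.

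Suppose that $\fn\subset\fp$. The intersection $P\cap P_u$ contains a maximal torus of $G''$. The Lie algebra of this torus contains a conjugate of $h''$ under $\exp\fn\subset P$. Hence $h''\in\fp$, and so $h\in\fp$. If $f''$ were in $\fp$, then $(u'',h'',f'')$ would act on $\fg/\fp$ with no positive weight, so with all weights zero. This contradicts the first paragraph of the proof. So (a) holds.
\end{proof}

\section{Killing fields}
We keep the notation of Section~\ref{sec:null}, and now assume that $\chi(M)\ne0$.

\subsection{The bundle of Borel subalgebras}
A Borel subalgebra of $\fk$ is a maximal solvable subalgebra. These form a flag variety $\cB$, possibly a point. Put $q=\dim\cB$, so that each Borel subalgebra has dimension $\dim\fk-q$. The local system $\fk$ gives flat bundles $\hat T\to T$ and $\hat M\to M$ with fiber $\cB$. The manifold $\hat M$ is compact. We call the fibers of the local projections $\hat T\to\cB$ \emph{slices}.

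Let $\hat E\to\hat T$ be the pullback of $E$, and define the $P$-equivariant map
\[
\Phi\colon\hat E\to\JJ\times\Gr(\fg),\qquad\Phi(e,\fb)=(j(e),\omega_e(\fb)).
\]
By Lemma~\ref{lem:frob}, the fibers of $\Phi$ are the orbits of the local automorphisms, and they have dimension $\dim\fk$. We identify $\fb$ with $\omega_e(\fb)$ when $e$ is understood. Since $\fb$ is its own normalizer in $\fk$,
\begin{equation}\label{eq:stab}
\operatorname{Lie}\operatorname{Stab}_P\Phi(e,\fb)=\fb\cap\fp .
\end{equation}

Flowing by Killing fields in a complement to $\fb$ identifies a neighborhood of $(x,\fb)\in\hat T$ with the product of a slice and an open subset of $\cB$. In such a \emph{product chart}, every subset invariant under local automorphisms is a product.

\begin{definition}
An \emph{invariant subvariety of level $d$} is a nonempty closed analytic subset $Z\subset\hat T$ of pure dimension $q+d$ which is preserved by all local automorphisms. It is \emph{prime} if it contains no other invariant subvariety of level $d$.
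\end{definition}

Such a $Z$ pulls back to a compact analytic subset $Z_M\subset\hat M$ of dimension $n-m+q+d$. In particular, a cycle on $\hat T$ which is invariant under local automorphisms is a finite linear combination of primes. Put
\[
L=\det(TM/\cF),\qquad\Theta=c_1(T_{\hat M/M})^q\,c_{n-m}(\cF),\qquad I(Z)=\int_{Z_M}c_1(L)^d\,\Theta,
\]
and extend $I$ linearly to invariant cycles. By Lemma~\ref{lem:prop},
\begin{equation}\label{eq:start}
I(\hat T)=\frac{\chi(M)}{\chi(G/P)}\int_{G/P}c_1(G/P)^m\int_{\cB}c_1(\cB)^q\ne0 .
\end{equation}

\begin{lemma}\label{lem:basic}
Let $Z$ have level $d\ge1$, and let $Z'_M\to Z_M$ be a finite \'etale cover of the normalization. Let $\Lambda$ be a line bundle on $Z'_M$ which has either a holomorphic connection, or transition functions locally pulled back from $\cB$. Then
\[
\int_{Z'_M}c_1(\Lambda)\,c_1(L)^{d-1}\,\Theta=0 .
\]
\end{lemma}
\begin{proof}
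The transition functions of $\det T_{\hat M/M}$ are locally pulled back from $\cB$. On a resolution of $Z'_M$, apply Lemma~\ref{lem:bott} to $\Lambda$ and $q$ copies of this bundle. For the subsheaf, take the one generated by the $1$-forms pulled back from $\cB$.
\end{proof}

\subsection{A fixed point theorem}
We lower the level by taking divisors of invariant sections, as one does to compute Chow groups under the action of a solvable group \cite{Brion}. The bundle $L$ need not have invariant sections, because isotropy can act on its fibers. We correct this with line bundles to which Lemma~\ref{lem:basic} applies.

\begin{proposition}\label{prop:cut}
If $Z$ is a prime of level $d\ge1$, then $I(Z)$ is a rational linear combination of the numbers $I(Z_i)$, for primes $Z_i$ of level $d-1$.
\end{proposition}
\begin{proof}
Let $V$ be the Zariski closure of $\Phi(\hat E|_Z)$. Given a closed $P$-stable subset of $V$, the components of $Z$ which map into it form an invariant set. As $Z$ is prime, this set is empty or all of $Z$. So $V$ is irreducible, and every branch of $Z$ has Zariski dense image in $V$. In particular, a constructible condition which holds on $\Phi(\hat E|_Z)$ holds on a dense open subset of $V$. We write $V^\circ$ for a smooth dense $P$-stable open subset, which we shrink as needed. Each $v\in V^\circ$ determines a Lie algebra $\fk_v\subset\fg$ and a Borel subalgebra $\fb_v$, and \eqref{eq:stab} holds at $v$.

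\smallskip
\emph{Step 1: the central torus.} Let $\ft_v$ be the set of elements of $\fp$ which are semisimple in $\fg$ and lie in the center of $\fk_v$. The intersection of this center with $\fp$ is abelian. It is the Lie algebra of the subgroup of $\operatorname{Stab}_P(v)$ which acts trivially on $\fk_v$. Hence $\ft_v$ is the Lie algebra of a torus. There are only countably many conjugacy classes of tori in $P$, so we can assume that all the $\ft_v$ are conjugate to a fixed $\ft_0$.

We claim that near a general point of $Z$, the space $\ft$ is a constant subspace of the local system $\fk$. Along a curve in $Z$ with parameter $w$, choose frames $e(w)\in E$ in which $\ft=\ft_0$. Given $s\in\ft_0$, let $\xi(w)$ be the central Killing field whose value at $e(w)$ is $s$. Differentiate this relation, using \eqref{eq:killing} and $\kappa(s,\cdot)=0$:
\[
0=\omega(\xi')+[s,\omega(e')].
\]
The first term is in the kernel of $\ad s$, because $\xi$ is central. The second is in its image. Since $\ad s$ is semisimple, both vanish. So $\xi'=0$, as claimed.

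It follows that $\ft$ extends to a local subsystem of $\fk$ on the normalization of $Z$. Along $Z$ its sections have values in $\fp$, so they are parallel by \eqref{eq:killing}. The weight spaces $\fg_\mu$ of $\ft$ are therefore parallel subbundles of the pullback of $E\times_P\fg$.

\smallskip
\emph{Step 2: the correcting bundles.} Filter $\fk$ by the powers of the nilpotent action of $[\fb,\fb]$. The associated graded space splits into generalized weight spaces $(\operatorname{gr}\fk)_a$ for $\fb$. Let $Z'$ be the finite \'etale cover of the normalization of $Z$ which parameterizes the orderings of the weights $a$ and of the weights $\mu$. On $Z'$ we have line bundles
\[
\Lambda_a=\det(\operatorname{gr}\fk)_a,\qquad\Lambda_\mu=\det\fg_\mu .
\]
These constructions commute with local automorphisms, so they give a cover $Z'_M\to Z_M$ and line bundles on it. The $\Lambda_a$ have transition functions pulled back from $\cB$. The $\Lambda_\mu$ have holomorphic connections, by Step 1. So Lemma~\ref{lem:basic} applies to all of them.

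The same recipe gives a finite \'etale $P$-equivariant cover $V'\to V^\circ$, and $P$-linearized algebraic line bundles on $V'$ which pull back to the $\Lambda_a$ and $\Lambda_\mu$. The bundle $L$ is the pullback of $V'\times\det(\fg/\fp)$.

\smallskip
\emph{Step 3: an invariant section.} Let $S$ be the identity component of the stabilizer of a point of $V'$. It is solvable, with Lie algebra $\fb\cap\fp$. Suppose that a cocharacter of $S$, with generator $s$, acts trivially on the fibers of all the $\Lambda_a$ and $\Lambda_\mu$. The first condition says that the semisimple operator $\ad s$ has only zero eigenvalues on $\fk$. So $s$ is central, and $s\in\ft$. The second then says that all weights of $s$ on $\fg$ vanish, so $s=0$. Hence the characters of $S$ on these fibers span its rational character space.

Thus at each point of $V'$ there are $N>0$, and a product $\Lambda$ of integer powers of the $\Lambda_a$ and $\Lambda_\mu$, such that $S$ acts trivially on the fiber of $L^N\otimes\Lambda$. There are countably many choices of exponents, and each works on a constructible set. So on each component of $V'$, one choice works on a dense open set. There the $P$-orbits in the total space of $L^N\otimes\Lambda$ meet each fiber in a finite set. Rational invariants separate general orbits (Rosenlicht \cite{Rosenlicht}), so some rational invariant on the total space is homogeneous of nonzero degree on the fibers. In other words, a positive power of $L^N\otimes\Lambda$ has a nonzero $P$-invariant rational section. Replace the bundle by such a power, with the same $N$ on all components of $V'$.

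The map $\Phi$, the weights, and the subspaces of $\fg$ used above are holomorphic on the frame bundle over all of $Z'$. So the section pulls back to a meromorphic section on $Z'$. This section is nonzero on every component and is invariant under local automorphisms. Its divisor pushes forward to an invariant cycle $C$ of level $d-1$. By Lemma~\ref{lem:basic},
\[
I(C)=\int_{Z'_M}c_1(L^N\otimes\Lambda)\,c_1(L)^{d-1}\,\Theta=N\deg(Z'/Z)\,I(Z).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:fixed}
There is a prime $Z_0$ of level $0$ with $I(Z_0)\ne0$. At every point $(e,\fb)\in\hat E$ over $Z_0$, we have $\fb\subset\fp$.
\end{corollary}
\begin{proof}
Start from \eqref{eq:start} and apply the proposition repeatedly. The set $Z_0$ meets each slice in a discrete set. The flows of $\fb$ preserve both $Z_0$ and the slice through our point, so they fix the point.
\end{proof}

\subsection{Polynomial curves}
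\begin{theorem}\label{thm:killing}
If $\chi(M)\neq0$, then $\fk_e\subset\fg'$ for every $e\in E$. In particular, if $P$ contains no simple factor of $G$, there are no nonzero local Killing fields.
\end{theorem}
\begin{proof}
Take $Z_0$ and $(e,\fb)$ as in Corollary~\ref{cor:fixed}. It is enough to show that $\fb\subset\fg'$ at this point. For then $\fk_e\cap\fg'$ is an ideal of $\fk_e$ which contains a Borel subalgebra, so it equals $\fk_e$. By \eqref{eq:killing}, the $\fg''$-component of a Killing field satisfies a homogeneous linear differential equation. So its vanishing propagates over the connected manifold $M$.

Suppose that $\fb\not\subset\fg'$. Let $S$ be the identity component of $\operatorname{Stab}_P\Phi(e,\fb)$. By \eqref{eq:stab} its Lie algebra is $\fb$, so Lemma~\ref{lem:curve} applies to it. By Lemma~\ref{lem:frob}, each $p\in S$ gives a local automorphism $\varphi_p$ with $\varphi_p(e)=ep$. In particular $S$ fixes $D^Nj(e)$ for every $N$. The flows of the Killing fields in $\fb$ are among the $\varphi_p$.

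We transfer invariant curves from the model to $T$ by development, a device used for example in \cite{FM}. For $A\in\fg\setminus\fp$, let $c(\tau)$ be the integral curve of $\vec A$ through $e$, defined for small $\tau$. Put
\[
J(\tau)=\exp(\tau A)\cdot j(c(\tau)).
\]
This is nonconstant by Lemma~\ref{lem:immersion}. Suppose that $p\in S$ satisfies
\[
p\exp(\tau A)=\exp(\psi(\tau)A)\,p(\tau),\qquad\psi(0)=0,\quad p(\tau)\in P.
\]
The curves $\varphi_p(c(\tau))$ and $c(\psi(\tau))p(\tau)$ both start at $ep$, and $\omega$ takes the value $A$ on both velocities. So they are equal, and
\begin{equation}\label{eq:transfer}
p\cdot J(\tau)=J(\psi(\tau)).
\end{equation}

In case (a) of Lemma~\ref{lem:curve}, take $A=f$ and $p=\exp(tu)$, so that $\psi(\tau)=\tau/(1+t\tau)$. Differentiating \eqref{eq:transfer} in $t$ gives $uJ=-\tau^2J'$. As $u$ is nilpotent, some power of $\tau^2\,d/d\tau$ kills $J$. A power series with this property is constant, a contradiction.

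So we are in case (b). Take $A$ and $h$ as there. We will show that $I(Z_0)=0$, contrary to the choice of $Z_0$.

\smallskip
\emph{Step 1: the development is a closed affine line.} The tensor $D^Nj(e)$ is fixed by $S$, so its components have nonnegative $h$-weights. Evaluating it on $N$ copies of $A$, we see that the components of $(\vec A^Nj)(e)\in\JJ$ have weights at least $N$. So $(\vec A^Nj)(e)=0$ for large $N$. Since $A$ is nilpotent, $J$ is a polynomial.

The Killing fields in $\fb$ are tangent to the image of $c$ in $T$, so their values along $c$ lie in $\C A+\fp$. By \eqref{eq:killing} they are parallel along $c$. Hence the development of the curve $(c(\tau),\fb)$ and of $\Phi$ is
\[
\Sigma(\tau)=(\exp(\tau A)o,\ J(\tau),\ \fb)\in G/P\times\JJ\times\Gr(\fg).
\]
This formula makes sense for all $\tau\in\C$. Its first component is an injective immersion and its second is proper. So it identifies $\C$ with a \emph{closed} algebraic curve $\Sigma$. By \eqref{eq:transfer}, $S$ preserves $\Sigma$.

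\smallskip
\emph{Step 2: an invariant subvariety of level $1$.} Let $Z_1\subset\hat T$ be the union of all germs of irreducible curves in slices which have a development lying in $\Sigma$. It is nonempty and invariant. We show that it is a closed analytic set.

Let $V_1$ be the closure of $\{v:(o,v)\in G\Sigma\}$. Since $S$ preserves $\Sigma$, we have $\dim G\Sigma\le\dim G+1-\dim\fb$. Therefore $\dim V_1\le\dim P+1-\dim\fb$. The closed invariant analytic set $\Phi^{-1}(V_1)/P\subset\hat T$ contains $Z_1$, and its dimension is at most
\[
\dim V_1+\dim\fk-\dim P\le q+1 .
\]
In a small product chart, it is the product of an open subset of $\cB$ with a set of dimension at most one. Consider a one dimensional branch of that set, normalized by a disk. As $\Sigma$ is closed, the identity theorem shows that the whole disk develops into $\Sigma$ as soon as one of its germs does. By invariance, this property does not depend on the $\cB$-coordinate. So $Z_1$ is locally a union of branches of dimension $q+1$ of $\Phi^{-1}(V_1)/P$. It is thus an invariant subvariety of level $1$. Its normalization $Z_1'$ is locally the product of a disk and an open subset of $\cB$.

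\smallskip
\emph{Step 3: a section vanishing exactly over $Z_0$.} In each such product, developing the disk into $\Sigma\cong\C$ defines a holomorphic function $\tau$, nonconstant on slices. Two developments of the same disk into $\Sigma$ differ by some $g\in G$. Then $g\Sigma\cap\Sigma$ is infinite, so $g$ lies in the stabilizer $\Gamma$ of $\Sigma$. The algebraic group $\Gamma$ acts on $\C$ by affine maps.

A point at which $\tau\in\Gamma\cdot0$ has its $\Phi$-values in $P\cdot\Phi(e,\fb)$, and so lies over $Z_0$. Apply this to the curve $(c(\tau),\fb)$. Since $Z_0$ is discrete in the slice, $0$ is an isolated point of the orbit $\Gamma\cdot0$. The orbit is therefore finite. Each element of $\Gamma$ multiplies the polynomial
\[
F(\tau)=\prod_{a\in\Gamma\cdot0}(\tau-a)
\]
by a nonzero constant. So the ratio of two local determinations of $F(\tau)$ is a nowhere zero function which is constant on slices.

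The functions $F(\tau)$ thus define a holomorphic section of a line bundle $\Lambda$ on $(Z'_1)_M$ whose transition functions are pulled back from $\cB$. The divisor of this section is effective, nonzero and invariant, and it lies over the prime $Z_0$. So it pushes forward to $\nu Z_0$ with $\nu>0$. By Lemma~\ref{lem:basic},
\[
\nu\,I(Z_0)=\int_{(Z_1')_M}c_1(\Lambda)\,\Theta=0 .\qedhere
\]
\end{proof}

\section{Locally symmetric varieties}
\subsection{The space of leaves}
\begin{proposition}\label{prop:leaves}
If $\chi(M)\ne0$, the leaves of the null foliation are compact, and the algebraic dimension of $M$ is at least $m$. Suppose moreover that $P$ contains no simple factor of $G$. Then the geometry is lifted from a geometry modelled on $G/P$, on a smooth projective variety $Y$ with ample canonical bundle.
\end{proposition}
\begin{proof}
Put $r=\dim\fk$. The fibers of $j$ have dimension $r$. By Theorem~\ref{thm:killing}, every $P$-orbit in the image of $j$ has dimension $\dim P-r$. The preimage of the closure of such an orbit is therefore a discrete invariant subset of $T$. It pulls back to a closed submanifold of $M$ whose components are leaves. So all leaves are compact.

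The Zariski closure of $j(E)$ is irreducible, of dimension at least $\dim G-r$, and its general orbit has dimension $\dim P-r$. By Rosenlicht's theorem it has $m$ algebraically independent invariant rational functions. As in \cite{Dum}, they pull back to algebraically independent meromorphic functions on $M$, constant on the leaves.

Now suppose that $G'=1$, so that $r=0$. Over a leaf, $j$ is a parallel section for the flat connection on $E_M\times_QP$. Its stabilizer is finite, so the monodromy is finite. On the corresponding finite cover of the leaf, the reduction to $Q$ gives an equivariant local biholomorphism to $P/Q$. This is a biholomorphism, as the cover is compact and $P/Q$ is simply connected. The monodromy then acts freely on $P/Q$. But every element of $P$ has a fixed point there, so the monodromy is trivial. Every leaf is thus a copy of $P/Q$. By Reeb stability, the space of leaves is a compact complex manifold $Y$. The transverse geometry descends to $Y$, and its lift is the given geometry.

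We have seen that $Y$ is Moishezon. It contains no rational curve, since the development of $j$ would be a nonconstant map $\PP^1\to\JJ$, by Lemma~\ref{lem:immersion}. A Moishezon manifold without rational curves is projective \cite[Corollary 1.3]{VP}. By Mori's theorem $K_Y$ is nef. Since $\chi(Y)=\chi(M)/\chi(P/Q)\ne0$, Lemma~\ref{lem:prop} gives $K_Y^m\ne0$, so $K_Y$ is big. Write $K_Y\sim_{\mathbb Q}\mathcal A+\Delta$ with $\mathcal A$ ample and $\Delta$ effective. For small $\varepsilon>0$, the cone theorem \cite{KM} and the absence of rational curves show that $K_Y+\varepsilon\Delta$ is nef. Adding $\varepsilon\mathcal A$, we see that $K_Y$ is ample.
\end{proof}

\subsection{The K\"ahler--Einstein metric}
The rest of this section follows the method of Kobayashi and Ochiai \cite{KO1,KO2}. For cominuscule models the conclusions are known \cite{McKayKE}. We include short proofs.

\begin{proposition}\label{prop:KE}
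Let $Y$ be a smooth projective variety with $K_Y$ ample and with a geometry $E\to Y$ modelled on $G/P$, where $P$ contains no simple factor of $G$. Then $G/P$ is a Hermitian symmetric space, and $Y$ is the quotient of the dual domain in $G/P$ by a discrete subgroup of $G$. The resulting flat geometry and the given one have the same bundle $E/P_+$, where $P_+$ is the unipotent radical of $P$. If $G$ is simple and the given geometry is normal, it is flat.
\end{proposition}
\begin{proof}
Give $Y$ the K\"ahler--Einstein metric of Aubin and Yau. Then $TY$ is semistable with respect to $K_Y$ \cite{Kobayashi}, of slope $-\mu<0$. Let $G_0$ be a Levi subgroup of $P$, and let $\fg=\bigoplus\fg_i$ be the grading with $\fp=\bigoplus_{i\ge0}\fg_i$. There is a linear function $\ell$ on weights, vanishing on the roots of $G_0$, such that the degree of the bundle associated to a $P$-module is the sum of $\ell$ over its weights.

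For each simple root $\alpha$ of $\fg_1$, the $G_0$-submodule of $\fg_{-1}$ containing the root $-\alpha$ is a $P$-submodule of $\fg/\fp$, of slope $-\ell(\alpha)$. So $\ell(\alpha)\ge\mu$. Hence $\ell\ge i\mu$ on the roots of $\fg_i$ for $i>0$. But the average of $\ell$ over all these roots is $\mu$. Therefore $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$.

The group $G_0$ is a reductive subgroup of $\operatorname{GL}(\fg_{-1})$ containing the scalars. So it is the stabilizer of a vector in a $\operatorname{GL}(\fg_{-1})$-module on which the scalars act trivially. The $G_0$-structure $E/P_+$ is thus defined by a holomorphic section of a Hermite--Einstein bundle of degree zero. By Bochner's theorem \cite{Kobayashi} this section is parallel. Consequently the bundle map
\[
\iota\colon\Omega^1\to\Omega^1\otimes\End TY,\qquad\iota(\Upsilon)(X)=[X,\Upsilon],
\]
is parallel, where we identify $\fg_{-1}^*$ with $\fg_1$.

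Local $G_0$-equivariant sections of $E\to E/P_+$ pull the $\fg_0$-component of $\omega$ back to local holomorphic connections on $TY$. Their differences lie in the image of $\iota$. So the Atiyah class of $TY$ comes from $H^1(Y,\Omega^1)$. The curvature $R$ of the metric represents this class, and it is harmonic by the Bianchi identity and the Einstein condition. Since $\iota$ is parallel, $R=\iota(\beta)$ for a harmonic $(1,1)$-form $\beta$. The trace of $[X,\Upsilon]$ on $\fg_{-1}$ is a nonzero multiple of the Killing form of $X$ and $\Upsilon$. Taking traces, we find that $\beta$ is a nonzero constant multiple of the K\"ahler form. So $R$ is parallel, and the universal cover $\tilde Y$ is a bounded symmetric domain.

The formula $R(X,\bar X')=[X,\beta(\bar X')]$ shows that the complexified holonomy algebra is $[\fg_{-1},\fg_1]=\fg_0$. It also identifies the complexified isometry algebra $T^{1,0}\oplus\fg_0\oplus T^{0,1}$ of $\tilde Y$ with $\fg$. So the compact dual is $G/P$. Under the Borel embedding, our $G_0$-structure and the standard one agree at a point. Both are parallel, so they agree everywhere. A deck transformation is a product of transvections and an isometry which fixes a point and has derivative in $G_0$. It therefore lies in $G$.

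Finally let $G$ be simple and the geometry normal. Unless $G/P=\PP^m$, a normal geometry is determined by its $G_0$-structure \cite[\S3.1]{CS}, so ours is flat. If $m=1$, there is no curvature. If $G/P=\PP^m$ with $m\ge2$, then $Y$ is a ball quotient. Our normal projective connection differs from the flat one by a holomorphic tensor $s^a_{bc}$, symmetric and trace free. Write $\nabla$ now for the Levi-Civita connection and $g$ for the metric, so that $R(X,\bar X')X''=-C(g(X,\bar X')X''+g(X'',\bar X')X)$ with $C>0$. In a unitary frame the Ricci identity gives
\[
\nabla_{\bar l}\nabla_as^a_{bc}=C(m-1)\,s^l_{bc}.
\]
Integration by parts yields $\int|\nabla_as^a_{bc}|^2=-C(m-1)\int|s|^2$. So $s=0$.
\end{proof}

\section{Uniformization}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Proposition~\ref{prop:model} identifies the model, and Lemma~\ref{lem:prop} shows that $\chi(M)\ne0$. Apply Proposition~\ref{prop:leaves} with $\sigma=0$, on a finite cover where the structure group is connected. The null foliation descends to $M$, and algebraic dimension is unchanged by finite covers.
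\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
A quotient of a bounded symmetric domain has a flat geometry modelled on the compact dual, with its full automorphism group.

Conversely, suppose that $M$ has a Cartan geometry. By Proposition~\ref{prop:model}, after passing to a finite cover we may assume that the model is $G/Q$. Take for $\sigma$ a nonzero section of $K_M^{N}$, with $N>0$. It is a tractor whose values span the line
\[
\bigl(\Lambda^n(\fg/\fq)^*\bigr)^{\otimes N}\subset(\Lambda^n\fg^*)^{\otimes N}.
\]
For $A\in\fp$ we have $A\sigma=-\vec A\sigma$, so $A$ preserves this line. The stabilizer of the line is $\fq$. Hence $P=Q$, which contains no simple factor of $G$. Propositions~\ref{prop:leaves} and~\ref{prop:KE} apply with $Y=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Suppose that $P\ne G$ for some choice of $\sigma$. As $G$ is simple, Propositions~\ref{prop:leaves} and~\ref{prop:KE} give (1). The group $P_+$ acts trivially on $P/Q$, so the bundle $M\to Y$ depends only on $E/P_+$. The flat geometry of $Y$ therefore lifts to $M$. A lift is normal just when the geometry below it is normal \cite[\S\S2.3--2.4]{Cap}. So if the given geometry is normal, it is flat.

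Otherwise $P=G$ for every $\sigma$. This says that $\kappa=0$ and that every tractor is parallel. A section of $(T^*M)^{\otimes k}$ is a tractor with values in $((\fg/\fq)^*)^{\otimes k}$. As it is parallel, its values span a $\fg$-module. The grading element of $\fq$ has only positive eigenvalues on this module, and has trace zero. So the module is zero, and (2) holds.

The two cases exclude each other, because in case (1) the pluricanonical forms of $Y$ pull back to nonzero covariant tensors on $M$.
\end{proof}

\section{Examples}
\begin{example}
The hypothesis $\chi(M)\ne0$ cannot be dropped. Complex tori have flat Cartan geometries and Kodaira dimension zero. In dimension at least $3$ they also carry curved normal projective connections \cite{BD}.
\end{example}

\begin{example}
Case (2) of Theorem~\ref{thm:simple} contains manifolds which are not K\"ahler. The twistor space of a closed oriented hyperbolic $4$-manifold has a flat projective connection and positive Euler characteristic. Its twistor lines have ample normal bundle and its fundamental group is infinite, so it admits no K\"ahler metric.
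\end{example}

\begin{example}
Simplicity of $G$ is needed for the flatness of normal geometries. Let $C_1$ and $C_2$ be curves of genus at least $2$, with projective structures and nonzero $1$-forms $\alpha_1,\alpha_2$. Let $u,h,f$ be the standard basis of $\mathfrak{sl}_2$. Give the trivial $\PP^1$-bundle over $C_1\times C_2$ the connection $d+\alpha_1u+\alpha_2f$. Together with the projective structures, this defines a geometry on $C_1\times C_2\times\PP^1$ modelled on $(\PP^1)^3$, with curvature $\alpha_1\wedge\alpha_2\otimes h$. It is normal, because the three terms of this product belong to different simple factors. The leaves of the null foliation are the fibers $\PP^1$.
\end{example}

\section{Conclusions}
For simple groups and nonzero Euler characteristic, all curved geometries come from locally symmetric varieties. What remains is the classification of the flat geometries in case (2), a problem about representations of fundamental groups. The twistor examples show that it includes conformally flat $4$-manifolds, and we have not addressed it.

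When $P$ contains some but not all of the simple factors of $G$, we have shown only that the leaves are compact and that there are $m$ independent meromorphic functions constant on them. The space of leaves can then have orbifold points. We expect it to be a locally symmetric orbifold, but the projectivity argument of Proposition~\ref{prop:leaves} does not cover that case.

\end{document}
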